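\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{observation}{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{On the growth exponent of semialgebraic functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a lower semicontinuous function on $\R^n$ described by any number of polynomials of degree at most $d$ satisfies a growth condition of order $N$ and a \L{}ojasiewicz inequality with exponent $1-1/N$, where $N\le\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n$. Minimizers need not be isolated, and no constraint qualification is required. The order $d^n$ is optimal, and in the \L{}ojasiewicz inequality a factor exponential in $n$ is necessary. For a single polynomial we obtain $N=(d-1)^n+1$. For $d\ge4$ and $n\ge 3$, this is optimal in the \L{}ojasiewicz inequality up to a factor of $8$.
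\end{abstract}

\noindent\textbf{Key words.} growth condition, \L{}ojasiewicz exponent, error bound, tilt stability, semialgebraic

\noindent\textbf{MSC codes.} 14P10, 49J52, 90C23, 90C31.

\section{Overview of results and literature review}
Convergence rates and stability estimates in optimization are expressed through the exponent of a growth condition or of a \L{}ojasiewicz inequality. Dom\'inguez Corella and L\^e \cite{DL} showed that this exponent cannot be bypassed: at a strict local minimizer, growth of order $p$ is equivalent to H\"older stability of order $1/(p-1)$ under linear perturbations. One would then like to know which exponent a given class of problems guarantees. We determine it, up to a factor depending only on the dimension, for functionals defined by polynomials.

\subsection{Overview of results}
Fix integers $n\ge1$ and $d\ge2$, and let $f:\R^n\to\R\cup\{+\infty\}$ be proper and lower semicontinuous. We say that $f$ has \emph{degree at most $d$} if there are finitely many real polynomials $p_i$ on $\R^n\times\R$, of degree at most $d$, such that the graph or the epigraph of $f$ is a union of sets of the form
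\begin{equation}\label{cells}
\{(x,y):\ \sign p_i(x,y)=\sigma_i\ \text{ for all } i\},\qquad \sigma_i\in\{-1,0,1\}.
\end{equation}
The number of polynomials is not restricted. This class contains polynomial objectives under polynomial constraints, maxima of polynomials, piecewise polynomial functions and implicitly defined algebraic functions.

A classical example shows what one may hope for.

\begin{observation}
The function
\[
f(x)=\max\big\{|x_2-x_1^d|,\dots,|x_n-x_{n-1}^d|,|x_n^d|\big\}
\]
has degree at most $d$ and a strict minimizer at the origin. Since $f(t,t^d,\dots,t^{d^{n-1}})=t^{d^n}$ for $t>0$, it satisfies no growth condition of order less than $d^n$.
\end{observation}

Our main result says that no function of degree at most $d$ is much worse. Put
\begin{equation}\label{N}
N(n,d):=\max_{1\le k\le n}\binom{n-1}{k-1}d^k(d-1)^{n-k},
\end{equation}
and let $\partial f$ denote the limiting subdifferential.

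\begin{theorem}\label{thm.main}
Let $f$ have degree at most $d$ and let $N=N(n,d)$. Fix $\bar x\in\dom f$ and $\delta>0$, and put $S:=\{x:f(x)\le f(\bar x)\}$. The following assertions hold.
\begin{itemize}
\item[(i)] (\L{}ojasiewicz inequality) There exist $\mu,\varepsilon>0$ such that, for all $x\in\B(\bar x,\delta)$ with $|f(x)-f(\bar x)|\le\varepsilon$,
\begin{equation}\label{KL}
\xi\in\partial f(x)\quad\implies\quad |f(x)-f(\bar x)|^{1-\frac1N}\le\mu\|\xi\|.
\end{equation}
\item[(ii)] (Growth condition) There exists $\gamma>0$ such that
\begin{equation}\label{growth}
x\in\B(\bar x,\delta)\setminus S\quad\implies\quad f(x)\ge f(\bar x)+\gamma\dist(x,S)^N.
\end{equation}
\end{itemize}
If at most $m\ge1$ of the polynomials $p_i$ are not affine, the maximum in \eqref{N} may be restricted to $k\le m$.
\end{theorem}

\begin{remark}
We have
\[
d^n\le N(n,d)\le\min\Big\{\tbinom{n-1}{\lfloor (n-1)/2\rfloor}d^n,\ d(2d-1)^{n-1}\Big\}.
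\]
By the observation, the theorem is therefore optimal up to a factor depending only on $n$, and exactly optimal for $n\le2$. Theorem~\ref{thm.bezout} shows that \eqref{KL} is false in general with $N=d^n$: a factor exponential in $n$ is needed.
\end{remark}

For a single polynomial we determine the worst \L{}ojasiewicz exponent up to an absolute constant.

\begin{theorem}\label{thm.poly}
The following assertions hold.
\begin{itemize}
\item[(i)] If $f$ is a polynomial of degree at most $d$, then \eqref{KL} and \eqref{growth} hold with $N=(d-1)^n+1$.
\item[(ii)] For all $d\ge4$ and $n\ge3$ there is a polynomial of degree at most $d$ for which \eqref{KL} fails at $\bar x=0$ for every $N<\frac18(d-1)^n$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm.main} gives error bounds and comparison inequalities whose exponents do not depend on the number of polynomials involved.

\begin{corollary}\label{cor.error}
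Let $K\subset\R^n$ be compact.
\begin{itemize}
\item[(i)] Let $g_i,h_j$ be finitely many polynomials of degree at most $d$, and suppose that the set $S=\{x: g_i(x)\le0,\ h_j(x)=0\text{ for all }i,j\}$ is nonempty. There exists $C>0$ such that
\[
\dist(x,S)^{N(n,d)}\le C\max_{i,j}\{0,g_i(x),|h_j(x)|\}\quad\text{for every }x\in K.
\]
\item[(ii)] Let $\varphi,\psi:K\to\R$ be continuous functions whose graphs are unions of sets \eqref{cells} with polynomials of degree at most $d$. If $\varphi^{-1}(0)\subset\psi^{-1}(0)$, there exists $C>0$ such that $|\psi|^{N(n+1,d)}\le C|\varphi|$ on $K$.
\end{itemize}
\end{corollary}

It also gives an a priori exponent in the stability estimates of \cite{DL}, whether or not the minimizer is strict.

\begin{corollary}\label{cor.tilt}
Let $f$ have degree at most $d$ and let $N=N(n,d)$. Suppose that $\bar x\in\dom f$ belongs to the set $S_\delta$ of minimizers of $f$ over $\B(\bar x,\delta)$. There exists $\kappa>0$ such that, for every $\xi\in\R^n$ and every $x\in\argmin_{\B(\bar x,\delta)}\{f-\langle\xi,\cdot\rangle\}$,
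\[
\dist(x,S_\delta)\le\kappa\|\xi\|^{\frac1{N-1}}\quad\text{and}\quad f(x)-f(\bar x)\le\kappa\|\xi\|^{\frac N{N-1}}.
\]
\end{corollary}

\begin{remark}
The same exponent enters convergence rates. Suppose that $N>2$, and that $f$ is bounded below and continuous on its domain. By \eqref{KL} and \cite{AB}, bounded sequences of the proximal point algorithm with constant step converge at the rate $O(k^{-1/(N-2)})$.
\end{remark}

\subsection{Literature review}
That \emph{some} exponent works in Theorem~\ref{thm.main} is well known; see \cite{BDL} for the nonsmooth setting. Exponents of the size obtained here were known at isolated zeros. Gwo\'zdziewicz \cite{G} proved the bound $(d-1)^n+1$ for a polynomial with an isolated zero. Koll\'ar \cite{K} proved growth of order $\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n$ at a strict local minimizer of a maximum of polynomials. These are the closest earlier results. Theorems~\ref{thm.main} and~\ref{thm.poly} remove the isolation hypothesis from both, with no loss in the exponent.

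Without isolation, the best bounds known to us are exponentially larger. For a single polynomial, D'Acunto and Kurdyka \cite{DK} obtained $d(3d-3)^{n-1}$, which was slightly improved in \cite{P}. For systems of equations, Kurdyka and Spodzieja \cite{KS} obtained $d(6d-3)^{n-1}$. For systems of $r$ inequalities, Li, Mordukhovich and Pham \cite{LMP} obtained an exponent of order $(3d)^{n+r}$. Basu and Mohammad-Nezhad \cite{BM} gave bounds independent of the number of polynomials. In the setting of Corollary~\ref{cor.error}(ii) their exponent is $(8d)^{2(n+7)}$, while ours is at most $2^nd^{n+1}$.

Over the complex numbers, B\'ezout-type exponents go back to \cite{JKS,CKT}, and our proof borrows several ideas from that side. \L{}ojasiewicz exponents are read off the divisors of a normalized blow-up in \cite{LJT}, and the multiplicities of such divisors are bounded by intersection theory in \cite{EL}. Theorem~\ref{thm.poly}(i) is a short step from these works, although we have not seen it stated. That limits of conormal varieties are Legendrian is classical \cite{LT}. The numbers in \eqref{N} are the polar degrees of complete intersections; compare \cite{NR}. The passage from \eqref{KL} to \eqref{growth} by Ekeland's principle is standard \cite{NT}.

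Our contribution is to place the real subgradients of an arbitrary function of degree at most $d$ on finitely many complex Legendrian varieties of controlled degree, and to prove the inequality on those varieties. The distance function and the curve of least slope, whose equations have high degree, then never have to be described.

\section{Preliminaries}

\subsection{Notation}
Norms are Euclidean, $\B(x,r)$ is a closed ball, and $\iota_V$ is the indicator function of a set $V$. A vector $\zeta$ is a \emph{proximal normal} to $V$ at $\bar z\in V$ if, for some $\rho\ge0$,
\[
\langle\zeta,z-\bar z\rangle\le\rho\|z-\bar z\|^2\quad\text{for all }z\in V\text{ near }\bar z.
\]
A vector $\xi$ is a \emph{proximal subgradient} of $f$ at $x$ if $(\xi,-1)$ is a proximal normal to the epigraph at $(x,f(x))$. The set $\partial f(x)$ consists of the limits of proximal subgradients at points $x_k\to x$ with $f(x_k)\to f(x)$. If $z\in\dom f$ is a local minimizer of $f+\sigma\|\cdot-z\|$, then $\partial f(z)$ contains a vector of norm at most $\sigma$. See \cite[Chapters 8 and 10]{RW} for these facts.

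\subsection{Legendrian varieties}
Let $(x,y,v)\in\C^n\times\C\times\C^n$ be coordinates on $\C^{2n+1}$, and put $\omega:=dy-\sum_iv_i\,dx_i$. An irreducible algebraic variety $\Lambda\subset\C^{2n+1}$ of dimension $n$ is \emph{Legendrian} if $\omega$ vanishes on its regular part.

If $v_l$ is not identically zero on $\Lambda$, an \emph{$l$-frame} is a list $u$ of $n-1$ distinct functions chosen among $x_1,\dots,x_n$ and the ratios $v_i/v_l$ with $i\ne l$. The \emph{degree} of a rational map $\Lambda\dashrightarrow\C^n$ is the number of points in a general fiber. It is zero if the map is not dominant.

We use three standard facts; see \cite{GR} for the first two and \cite{MS} for the third.
\begin{itemize}
\item[(F1)] A normal variety is smooth outside a set of codimension at least two. A rational function on it is regular at a point if it has nonnegative order along every prime divisor through that point.
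\item[(F2)] Let $T$ be a complex variety of pure dimension $a$, and let $H:T\to\C^a$ be holomorphic near a point $P$ that is isolated in its fiber. Then $P$ has arbitrarily small neighborhoods on which $H$ has finite fibers and whose images are neighborhoods of $H(P)$.
\item[(F3)] Consider $a+b$ polynomial equations on $\C^a\times\PP^b$, the $i$th of degree at most $d_i$ in the first variables and homogeneous of degree $e_i$ in the second. The number of isolated solutions is at most the coefficient of $A^aB^b$ in $\prod_i(d_iA+e_iB)$.
\end{itemize}

\subsection{Technical lemmas}
The first lemma is a \L{}ojasiewicz inequality on a Legendrian variety.

\begin{lemma}\label{lem.leg}
Let $\Lambda$ be Legendrian and let $N\ge2$ be an integer. Suppose that one of the following conditions holds.
\begin{itemize}
\item[(a)] For every $l$ and every $l$-frame $u$, the map $(y,u)$ has degree at most $N$.
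\item[(b)] For every $l$ and every $l$-frame $u$, the map $(v_l,u)$ has degree at most $N-1$.
\end{itemize}
Then every $P\in\Lambda$ has a neighborhood in $\Lambda$ on which $|y-y(P)|^{1-1/N}\le C\|v\|$ for some $C>0$.
\end{lemma}

\begin{proof}
We may assume that $y$ is not constant on $\Lambda$. Since $\omega$ vanishes, $v$ is then not identically zero. Let $X$ be the normalization of the closure of
\[
\{(x,y,v,[v]):\ (x,y,v)\in\Lambda,\ v\ne0\}\subset\C^{2n+1}\times\PP^{n-1}.
\]
The projection $\pi:X\to\Lambda$ is proper, surjective and birational. We regard functions on $\Lambda$ as functions on $X$. Near each point of $X$ there is an index $l$ such that all the ratios $v_i/v_l$ are regular.

Let $E$ be a prime divisor of $X$ on which $v=0$, and let $Q$ be a general point of $E$. Near $Q$, both $X$ and $E$ are smooth, $E=\{s=0\}$ for a local coordinate $s$, and the ratios $v_i/v_l$ are regular for some $l$. Moreover $v_l$ is a unit times $s^r$, with $r\ge1$. The identity $dy=\sum v_i\,dx_i$ shows that $dy$ is divisible by $s^r$. Hence $y$ has a constant value $y_E$ on $E$, and $y-y_E$ is a unit times $s^e$ for some $e\ge1$. The derivative $\partial y/\partial s$ has order exactly $e-1$ along $E$, so
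\begin{equation}\label{re}
r\le e-1.
\end{equation}

Normalization is a finite map, and $y$ and $v$ are constant on $E$. Therefore $(x,[v]):E\to\C^n\times\PP^{n-1}$ has finite fibers. Since $\dim E=n-1$, some $l$-frame $u$ restricts to algebraically independent functions on $E$. As $Q$ is general, $(s,u)$ is a system of local coordinates on $X$ at $Q$.

It follows that $(y,u)$ takes a general value near $(y,u)(Q)$ at $e$ distinct points near $Q$. Since $\pi$ is birational, $(y,u)$ has degree at least $e$ on $\Lambda$. In the same way, $(v_l,u)$ has degree at least $r$. Under (a) we get $e\le N$, and under (b) we get $r\le N-1$. In either case \eqref{re} gives
\begin{equation}\label{ratio}
Nr\le(N-1)e.
\end{equation}

Now let $Q'\in\pi^{-1}(P)$, choose $l$ such that the ratios $v_i/v_l$ are regular at $Q'$, and consider the rational function $(y-y(P))^{N-1}/v_l^N$. A prime divisor through $Q'$ along which it could have a pole is a divisor $E$ as above, and $y_E=y(P)$. By \eqref{ratio} there is no such pole, so the function is regular at $Q'$ by (F1). Thus $|y-y(P)|^{N-1}\le C\|v\|^N$ on a neighborhood of the compact set $\pi^{-1}(P)$. Since $\pi$ is proper and surjective, the same holds on a neighborhood of $P$.
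\end{proof}

We next construct the varieties to which the lemma will be applied. Let $p=(p_1,\dots,p_k)$ be polynomials of degree at most $d$ in $(x,y)$, and let $c\in\C^k$. Let $T^\circ$ be the set of points $(t,x,y,v)\in\C\times\C^{2n+1}$ such that
\begin{equation}\label{T}
p(x,y)=tc,\qquad \text{the }\nabla p_i(x,y)\text{ are linearly independent},\qquad (v,-1)\in\spn_i\nabla p_i(x,y).
\end{equation}
Let $T$ be its Zariski closure, and put
\[
L(p,c):=\{(x,y,v):(0,x,y,v)\in T\}.
\]

\begin{lemma}\label{lem.limit}
Every irreducible component $\Lambda$ of $L(p,c)$ is Legendrian. For every $l$-frame $u$, the map $(y,u)$ on $\Lambda$ has degree at most $\binom{n-1}{k-1}d^k(d-1)^{n-k}$, and it has degree zero if $k>n$.
\end{lemma}

\begin{proof}
The first two conditions in \eqref{T} define a manifold of dimension $n+2-k$ in the variables $(t,x,y)$, on which $t$ is a submersion. Over the open subset where $\partial_yp\ne0$, the set $T^\circ$ is a bundle of affine spaces of dimension $k-1$. Hence $T$ has pure dimension $n+1$, the function $t$ is nonconstant on each of its components, and $T\setminus T^\circ$ has dimension at most $n$. In particular $\dim\Lambda=n$.

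On $T^\circ$, write $(v,-1)=\sum\lambda_i\nabla p_i$. Then $-\omega=\sum\lambda_i\,dp_i=(\sum\lambda_ic_i)\,dt$, so $\omega\wedge dt=0$. On the normalization of $T$, choose a prime divisor $\widetilde\Lambda$ that maps onto $\{0\}\times\Lambda$. Near a general point of $\widetilde\Lambda$ there is a local coordinate $s$ with $\widetilde\Lambda=\{s=0\}$ and $t=s^e$. We have $\omega\wedge ds=0$ where $s\neq0$, and hence everywhere near that point. So $\omega$ vanishes on $\widetilde\Lambda$. Since $\widetilde\Lambda\to\Lambda$ is generically a local isomorphism, $\Lambda$ is Legendrian.

Let $D\ge1$ be the degree of $(y,u)$. A general value $w$ has $D$ preimages in $\Lambda$. They satisfy $v_l\ne0$ and lie on no other component of $L(p,c)$. They therefore give $D$ isolated points of the fiber of
\[
H:=(t,y,u):T\dashrightarrow\C^{n+1}
\]
over $(0,w)$. Apply (F2) to disjoint neighborhoods of these points. The image under $H$ of the part of $T\setminus T^\circ$ lying in these neighborhoods has measure zero. Hence some fiber of $H$ has at least $D$ isolated points in $T^\circ\cap\{v_l\ne0\}$.

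Suppose that $u$ contains $j\le n-1$ ratios. On this fiber $t$, $y$ and $n-1-j$ of the coordinates $x_i$ are fixed, and $j$ ratios have prescribed values $v_i/v_l=w_i$. Consider, in the remaining $j+1$ coordinates of $x$ and in $[\lambda]\in\PP^{k-1}$, the $k+j$ equations
\[
p(x,y)=tc,\qquad \sum_{a=1}^k\lambda_a\big(\partial_{x_i}p_a-w_i\,\partial_{x_l}p_a\big)(x,y)=0\quad\text{for the $j$ indices $i$}.
\]
Each of the $D$ points gives a solution through $(v,-1)=\sum\lambda_a\nabla p_a$, and distinct points give distinct solutions.

These solutions are isolated. Indeed, independence of the gradients and nonvanishing of $\sum\lambda_a\partial_yp_a$ and $\sum\lambda_a\partial_{x_l}p_a$ are open conditions. Under these conditions, solutions correspond bijectively and continuously to points of the fiber in $T^\circ$. By (F3), $D$ is at most the coefficient of $A^{j+1}B^{k-1}$ in $(dA)^k((d-1)A+B)^j$. This coefficient is zero unless $k\le j+1$, in which case it equals
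\[
\binom j{k-1}d^k(d-1)^{j+1-k}\le\binom{n-1}{k-1}d^k(d-1)^{n-k}.\qedhere
\]
\end{proof}

These varieties contain all the real normals, including those at singular points.

\begin{lemma}\label{lem.real}
Let $V\subset\R^{n+1}$ be the common zero set of real polynomials $p_1,\dots,p_m$. There is a finite union $L$ of sets $L((p_i)_{i\in I},c)$, with $\emptyset\ne I\subset\{1,\dots,m\}$, such that $(\bar z,v)\in L$ whenever $(v,-1)$ is a proximal normal to $V$ at $\bar z$.
\end{lemma}

\begin{proof}
Consider the vectors $b\in\R^m$ such that, for some nonempty $I$ and some choice of signs, $(\pm b_i)_{i\in I}$ is a critical value of $(p_i)_{i\in I}$. They form a semialgebraic set, which has measure zero by Sard's theorem. Hence there is a vector $b$ with positive entries whose ray meets this set in finitely many points. Let $L$ be the union of the sets $L((p_i)_{i\in I},(\pm b_i)_{i\in I})$ over all nonempty $I$ and all signs.

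Let $\zeta=(v,-1)$ be a proximal normal at $\bar z$, with constant $\rho$ on a closed ball $B$ centered at $\bar z$. Put
\[
\phi(z):=-\langle\zeta,z-\bar z\rangle+(\rho+1)\|z-\bar z\|^2,
\]
so that $\phi(z)\ge\|z-\bar z\|^2$ on $V\cap B$. For $t>0$, let $z_t$ minimize $\phi$ over the compact set $\{z\in B:|p_i(z)|\le tb_i\text{ for all }i\}$. We have $\phi(z_t)\le0$, and the cluster points of $z_t$ as $t\to0$ lie in $V\cap B$. Therefore $z_t\to\bar z$.

For small $t$, the point $z_t$ is interior to $B$, and the gradients of the active constraints $p_i(z_t)=\pm tb_i$ are independent by the choice of $b$. By Lagrange's rule,
\[
\zeta_t:=\zeta-2(\rho+1)(z_t-\bar z)
\]
lies in their span. Since $\zeta_t\to\zeta$, at least one constraint is active, and $\zeta_t$ is a multiple of a vector $(v_t,-1)$ with $v_t\to v$. Along a sequence $t\to0$, the active set and the signs are constant. The points $(t,z_t,v_t)$ then belong to the corresponding set $T^\circ$, so $(\bar z,v)\in L$.
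\end{proof}

Let $N(n,d,m)$ denote the maximum in \eqref{N} restricted to $k\le m$. It is at least $2$ for $m\ge1$. The three lemmas combine as follows.

\begin{corollary}\label{cor.normals}
Let $V\subset\R^{n+1}$ be the common zero set of at most $m$ real polynomials of degree at most $d$, and let $N=N(n,d,m)$. Let $K\subset\R^n$ be compact and $\bar y\in\R$. There exist $\mu,\varepsilon>0$ such that
\[
|y-\bar y|^{1-\frac1N}\le\mu\|v\|
\]
whenever $x\in K$, $|y-\bar y|\le\varepsilon$ and $(v,-1)$ is a proximal normal to $V$ at $(x,y)$.
\end{corollary}

\begin{proof}
It suffices to consider $\|v\|\le1$. Let $L$ be the set given by Lemma~\ref{lem.real}. By Lemmas~\ref{lem.limit} and~\ref{lem.leg}(a), applied to its finitely many components, the inequality holds in $L$ near each point of the compact set
\[
L\cap\{x\in K,\ y=\bar y,\ \|v\|\le1\}.
\]
Finitely many of these neighborhoods cover $L\cap\{x\in K,\ |y-\bar y|\le\varepsilon,\ \|v\|\le1\}$ if $\varepsilon$ is small.
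\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm.main}}
Put $\bar y:=f(\bar x)$. We prove the refined statement, with $N=N(n,d,m)$.

\smallbreak
\noindent\textbf{Part 1.} \emph{Proof of (i).} It suffices to prove \eqref{KL} for proximal subgradients, for an arbitrary radius $\delta$. The limiting case follows by passing to the limit, after decreasing $\delta$ and $\varepsilon$ slightly. We may also assume that $\|\xi\|$ is smaller than any fixed positive number, since otherwise \eqref{KL} holds after enlarging $\mu$.

Let $G$ be the graph or epigraph described by the polynomials $p_i$. Let $\xi$ be a proximal subgradient at $x$, and put $z:=(x,f(x))$. Then $(\xi,-1)$ is a proximal normal to $G$ at $z$. Let $I:=\{i:p_i(z)=0\}$, and let $V_I$ be the common zero set of the $p_i$ with $i\in I$. At points of $V_I$ near $z$, all the polynomials have the same signs as at $z$, so these points belong to $G$. Hence $(\xi,-1)$ is a proximal normal to $V_I$ at $z$. There are finitely many sets $I$, so we may fix one.

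Let $H\supset V_I$ be the affine subspace defined by those $p_i$, $i\in I$, that are affine. Suppose first that $y$ is constant on $H$. If this constant is $\bar y$, then \eqref{KL} is trivial. If not, the case is excluded by taking $\varepsilon$ small.

Otherwise there is an affine retraction $\Pi:\R^{n+1}\to H$ of the form $\Pi(x,y)=(Ax+yb+x_0,\,y)$. The set $\Pi^{-1}(V_I)$ is defined by at most $m$ polynomials of degree at most $d$. Since $\Pi(z)=z$, the vector $(A^\top\xi,\langle b,\xi\rangle-1)$ is a proximal normal to this set at $z$. For small $\xi$ it is a positive multiple of $(v,-1)$, with $\|v\|\le2\|A\|\|\xi\|$. Corollary~\ref{cor.normals} now gives \eqref{KL}.

\smallbreak
\noindent\textbf{Part 2.} \emph{(i) implies (ii).} Let $\mu,\varepsilon$ be the constants in (i) for the radius $\delta+1$, and fix $\sigma>0$ with $\mu\sigma N<1$. Put $g:=\max\{f-\bar y,0\}^{1/N}$. Let $x\in\B(\bar x,\delta)\setminus S$ satisfy $f(x)\le\bar y+\varepsilon$. We claim that
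\begin{equation}\label{claim}
g(x)\ge\sigma\min\{\dist(x,S),1\}.
\end{equation}

Suppose not. Ekeland's principle gives a minimizer $z$ of $g+\sigma\|\cdot-z\|$ with $g(z)\le g(x)$ and
\[
\|z-x\|\le g(x)/\sigma<\min\{\dist(x,S),1\}.
\]
Thus $z\in\B(\bar x,\delta+1)$ and $0<f(z)-\bar y\le\varepsilon$. By lower semicontinuity, $f>\bar y$ near $z$. For $z'$ near $z$ with $f(z')<f(z)$, concavity of $t\mapsto t^{1/N}$ gives
\[
\frac{f(z)-f(z')}{Ng(z)^{N-1}}\le g(z)-g(z')\le\sigma\|z'-z\|.
\]
So $z$ is a local minimizer of $f+\sigma Ng(z)^{N-1}\|\cdot-z\|$, and some $\xi\in\partial f(z)$ satisfies $\|\xi\|\le\sigma Ng(z)^{N-1}$. By \eqref{KL}, $g(z)^{N-1}\le\mu\sigma Ng(z)^{N-1}$, a contradiction.

Since $\dist(x,S)\le\delta$ on $\B(\bar x,\delta)$, inequality \eqref{claim} gives \eqref{growth} when $f(x)\le\bar y+\varepsilon$. When $f(x)>\bar y+\varepsilon$, inequality \eqref{growth} holds with $\gamma=\varepsilon\delta^{-N}$. \qed

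\subsection{Proof of Theorem~\ref{thm.poly}}
\noindent\textbf{Part 1.} \emph{The upper bound.} The variety $\Lambda=\{(x,f(x),\nabla f(x)):x\in\C^n\}$ is Legendrian. Suppose that the $l$-frame $u$ contains $j$ ratios. A general fiber of $(v_l,u)$ is obtained by fixing $n-1-j$ coordinates of $x$ and the values of $j+1$ partial derivatives of $f$. By B\'ezout's theorem it has at most $(d-1)^{j+1}\le(d-1)^n$ points.

So Lemma~\ref{lem.leg}(b) applies with $N=(d-1)^n+1$. Restricting to real points and using compactness gives \eqref{KL}. Part~2 of the previous proof then gives \eqref{growth}.

\smallbreak
\noindent\textbf{Part 2.} \emph{The lower bound.} Suppose that we have monomials $x^{\alpha_1},\dots,x^{\alpha_n}$ with linearly independent exponent vectors, and positive weights $q=(q_1,\dots,q_n)$ with $\langle\alpha_j,q\rangle=1$ for all $j$. Choose real numbers $c_j$ with $\sum c_j\alpha_j=e_1$, and put $f:=\sum c_jx^{\alpha_j}$. Pairing with $q$ gives $\sum c_j=q_1$.

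On the curve $x=(\tau^{q_1},\dots,\tau^{q_n})$, $\tau>0$, every one of the monomials equals $\tau$. Therefore
\[
f(x)=q_1\tau,\qquad\nabla f(x)=\tau^{1-q_1}e_1,
\]
and \eqref{KL} at the origin requires $N\ge1/q_1$. It remains to make $q_1$ small.

Let $a:=d-1$ and $h:=\lfloor d/2\rfloor\ge2$. Take the monomials $x_n^a$ and $x_i^ax_{i+1}$ for $3\le i<n$. They have weight one for
\[
q_i=\frac1d\Big(1+\frac{(-1)^{n-i}}{a^{n-i+1}}\Big)\in\Big(0,\frac1a\Big],\qquad 3\le i\le n.
\]
Put $\eta:=dq_3-1$, so that $|\eta|=a^{-(n-2)}$. Let $(b,b')=(h-1,h)$ if $\eta>0$, and $(b,b')=(h,h-1)$ otherwise. Add the two monomials
\[
x_2^{b}\,x_3^{d-2b}\qquad\text{and}\qquad x_1^{b'}x_2^{b'}x_3^{d-2b'}.
\]
They have weight one for
\[
q_2=2q_3-\frac\eta b=\frac{1-(d-2b)q_3}{b}>0,\qquad q_1=\frac{\eta(b'-b)}{bb'}=\frac1{h(h-1)(d-1)^{n-2}}.
\]
All the monomials have degree at most $d$, and their exponent matrix is triangular with nonzero diagonal. Finally, $h(h-1)\ge(d-1)^2/8$ for $d\ge4$. \qed

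\subsection{Proof of Corollary~\ref{cor.error}}
For (i), the function $\max_{i,j}\{0,g_i,|h_j|\}$ has degree at most $d$. Apply \eqref{growth} at a point of $S$, with a ball containing $K$.

For (ii), we may assume that $\varphi$ has a zero. Define $F$ on $\R^{n+1}$ by $F(x,t):=|\varphi(x)|$ if $x\in K$ and $t=\psi(x)$, and $F(x,t):=+\infty$ otherwise. This function is lower semicontinuous and has degree at most $d$. Its zero set lies in $\R^n\times\{0\}$, so the distance from $(x,\psi(x))$ to that set is at least $|\psi(x)|$. Apply \eqref{growth} to $F$ at one of its zeros, with a ball containing $\dom F$. \qed

\subsection{Proof of Corollary~\ref{cor.tilt}}
Since $d\ge2$, the function $f+\iota_{\B(\bar x,\delta)}$ has degree at most $d$. Let $x'$ be a point of $S_\delta$ nearest to $x$. As in the strict case treated in \cite{DL}, growth and the minimality of $x$ give
\[
\gamma\|x-x'\|^N\le f(x)-f(x')\le\|\xi\|\|x-x'\|.
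\]
Both estimates follow, with $\kappa=\gamma^{-1/(N-1)}$. \qed

\section{Further discussion}

\subsection{The B\'ezout number is not an upper bound}
The observation in the first section suggests that the binomial coefficients in \eqref{N} might be an artifact of the proof. They cannot simply be removed.

\begin{theorem}\label{thm.bezout}
There exists $d_0$ with the following property. For all $d\ge d_0$ and $n=5r$ with $r\ge1$, there is a function on $\R^n$ of degree at most $d$ for which \eqref{KL} fails at $\bar x=0$ for every $N<1.1^{\,r}d^n$.
\end{theorem}

\begin{proof}
We restrict a monomial to a surface in $\R^5$ defined by three trinomials whose leading binomials are multiplicatively dependent.

\smallbreak
\noindent\textbf{Part 1.} \emph{The exponents.} Consider the following vectors of $\Z^5$, each with coordinate sum at most $4$:
\[
\begin{array}{lll}
\alpha_1=(0,3,0,0,1),&\beta_1=(3,0,1,0,0),&\nu_1=(0,0,0,4,0),\\
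\alpha_2=(0,0,1,0,0),&\beta_2=(0,3,0,1,0),&\nu_2=(0,0,0,0,4),\\
\alpha_3=(3,0,0,1,0),&\beta_3=(0,0,0,0,1),&\nu_3=(0,4,0,0,0).
\end{array}
\]
Put $\bar\gamma_j:=\alpha_j-\beta_j$ and $\bar\rho_j:=\nu_j-\beta_j$. Then $\bar\gamma_1+\bar\gamma_2+\bar\gamma_3=0$. The matrix with rows $\bar\gamma_1$, $\bar\gamma_2$, $\bar\rho_1-\bar\rho_3$, $\bar\rho_2-\bar\rho_3$ is
\[
M=\begin{pmatrix}-3&3&-1&0&1\\0&-3&1&-1&0\\-3&-4&-1&4&1\\0&-7&0&-1&5\end{pmatrix}.
\]
It annihilates $\bar w:=(0,4,19,7,7)$, and the minor obtained by deleting its third column is $285$. Its vector of signed maximal minors is therefore $\pm15\bar w$. Also, $\langle\bar\rho_j,\bar w\rangle=9$ for $j=1,2,3$.

The matrix $M'$ formed by the last four columns of $M$ is singular. By the Smith normal form, $M'=U\Delta U'$ with $U,U'$ unimodular and $\Delta$ diagonal and singular. Let $\Sigma$ be the matrix of a $4$-cycle, possibly with the sign of one entry changed. Then $\det(s\Delta+\Sigma)=\det\Sigma$ for every $s$.

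For a large integer $s$, put $M_s:=sM+(0\,|\,U\Sigma U')$. The last four columns of $M_s$ have determinant $\pm1$, with a sign that we can choose. With the right choice, the signed maximal minors give a vector $w$ such that
\begin{equation}\label{w}
M_sw=0,\qquad w_1=1,\qquad w=15s^4\bar w+O(s^3).
\end{equation}

Put $\rho_3:=s\bar\rho_3$. Define $\gamma_1,\gamma_2,\rho_1,\rho_2$ by requiring the rows of $M_s$ to be $\gamma_1$, $\gamma_2$, $\rho_1-\rho_3$, $\rho_2-\rho_3$, and put $\gamma_3:=-\gamma_1-\gamma_2$. Then $\gamma_j=s\bar\gamma_j+O(1)$ and $\rho_j=s\bar\rho_j+O(1)$. For large $s$, all the $w_i$ are positive, $\langle\gamma_j,w\rangle=0$, and the three numbers $\langle\rho_j,w\rangle$ have a common value $\theta>0$.

\smallbreak
\noindent\textbf{Part 2.} \emph{The coefficients.} The vector $e_3-w_3e_1$ is orthogonal to $w$, so it lies in the row space of $M_s$. Hence there are numbers $\kappa_j$ with $\kappa_1+\kappa_2+\kappa_3=0$ such that
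\begin{equation}\label{kappa}
e_3-w_3e_1-\sum_j\kappa_j\rho_j\in\spn\{\gamma_1,\gamma_2\}.
\end{equation}

For large $s$, no $\kappa_j$ vanishes. Otherwise $e_3-w_3e_1$ would lie in the span of three independent integer vectors with entries $O(s)$, all orthogonal to $w$. By Cramer's rule, their orthogonal complement is spanned by integer vectors with entries $O(s^3)$. One of these, say $w'$, has $w_1'\ne0$. Then $w_3'=w_3w_1'$ gives $w_3=O(s^3)$, contradicting \eqref{w}.

Let $V\subset\R^5$ be defined by
\[
(x_1\cdots x_5)^C\,x^{s\beta_j}\big(x^{\gamma_j}-1-\kappa_jx^{\rho_j}\big)=0,\qquad j=1,2,3.
\]
For a large integer $C$ independent of $s$, the left-hand sides are polynomials of degree at most $4s+O(1)$ that vanish at the origin. Put $f:=x_3^{4s}+\iota_V$.

\smallbreak
\noindent\textbf{Part 3.} \emph{A curve of small subgradients.} Fix a large $s$. For small $\tau>0$, substitute $x_i=\tau^{w_i}e^{z_i}$ and put $t:=\tau^\theta$. For $z$ near $0$, the equations of $V$ become
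\[
\langle\gamma_j,z\rangle=\log\big(1+t\kappa_je^{\langle\rho_j,z\rangle}\big),\qquad j=1,2,3.
\]
Replace the third equation by the sum of all three, divided by $t$. This gives an equivalent system $G_t(z)=0$ that is analytic at $t=0$, with
\[
G_0(z)=\Big(\langle\gamma_1,z\rangle,\ \langle\gamma_2,z\rangle,\ \sum_j\kappa_je^{\langle\rho_j,z\rangle}\Big).
\]
We have $G_0(0)=0$, and $e_1$ together with the rows of $DG_0(0)$ is linearly independent. So $\{G_t=0,\ z_1=0\}$ is a smooth curve near the origin.

For $t=0$, use the coordinates $a=\langle\rho_1-\rho_3,z\rangle$ and $b=\langle\rho_2-\rho_3,z\rangle$. The curve is $\kappa_1e^a+\kappa_2e^b=\kappa_1+\kappa_2$. On it, by \eqref{kappa},
\[
z_3=\kappa_1a+\kappa_2b=-\tfrac12(\kappa_1a^2+\kappa_2b^2)+O(|a|^3+|b|^3).
\]
The tangent direction is $(\kappa_2,-\kappa_1)$, and $\kappa_1\kappa_2^2+\kappa_2\kappa_1^2=-\kappa_1\kappa_2\kappa_3\ne0$. Thus $z_3$ has a nondegenerate critical point at the origin of the curve.

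By the implicit function theorem, this critical point persists for small $t$, at a point $z(t)\to0$. At that point, $e_3-\lambda(t)e_1$ lies in the row space of $DG_t$ for some $\lambda(t)$, and $\lambda(t)\to w_3$ by \eqref{kappa}.

We have found points $x(\tau)\to0$ near which $V$ is a smooth surface, and at which
\begin{equation}\label{tangent}
\frac{dx_3}{x_3}=\lambda\,\frac{dx_1}{x_1}\quad\text{on the tangent space of }V.
\end{equation}
Hence $\xi=4s\lambda\,x_3^{4s}x_1^{-1}e_1$ is a proximal subgradient of $f$ at $x(\tau)$. With $\ell:=4sw_3$, we have $f(x(\tau))\asymp\tau^{\ell}$ and $\|\xi\|\asymp\tau^{\ell-1}$. So \eqref{KL} fails for $N<\ell$.

Given a large $d$, take the largest $s$ for which the polynomials above have degree at most $d$. Then $4s=d+O(1)$, and \eqref{w} gives
\[
\ell=\Big(\frac{285}{256}+o(1)\Big)d^5>1.1\,d^5.
\]
This proves the case $r=1$.

\smallbreak
\noindent\textbf{Part 4.} \emph{Iteration.} Take $r$ copies of $V$. Add the constraints that the variable $x_1$ of each copy equals the monomial $x_3^{4s}$ of the preceding copy, and use the monomial $x_3^{4s}$ of the last copy as objective. Choose in each copy the point $x(\tau)$ with the required first coordinate. The constraint gradients are independent there, by their block triangular structure.

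Multiplying the relations \eqref{tangent}, we obtain points with objective value $\asymp\tau^{\ell^r}$ and a proximal subgradient of norm $\asymp\tau^{\ell^r-1}$. So \eqref{KL} fails for $N<\ell^r$.
\end{proof}

\subsection{What remains open}
For large $d$ and $n$ divisible by $5$, the optimal $N$ in \eqref{KL} lies between $(1.1^{1/5}d)^n$ and $d(2d-1)^{n-1}$. We do not know the exact exponential rate.

The examples in Theorems~\ref{thm.poly}(ii) and~\ref{thm.bezout} concern \eqref{KL} only. In particular, we do not know whether \eqref{growth} always holds with $N=d^n$ when $n\ge3$.

\section{An application to quadratically constrained problems}
Consider the problem of minimizing a quadratic function on $\R^n$ subject to $m-1$ quadratic equations or inequalities and any number of affine constraints. No convexity is assumed. Let $f$ be the sum of the objective and the indicator function of the feasible set, which we assume to be nonempty.

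For convex quadratic inequality systems, error bounds hold with an exponent that depends only on the number of constraints \cite{WP}. For one nonconvex quadratic equation together with affine constraints, the exponent is $2$ \cite{LS}. We show that, for fixed $m$, the worst exponent in the nonconvex case is at most polynomial in the dimension, and that dependence on the dimension is unavoidable for $m\ge5$.

\begin{theorem}\label{thm.qcqp}
The following assertions hold.
\begin{itemize}
\item[(i)] Inequalities \eqref{KL} and \eqref{growth} hold for $f$ with some $N\le2^mn^{m-1}$.
\item[(ii)] Let $r\ge1$ and $D\ge2$ be integers. There is a problem with $m=4r+1$ and $n=r(D+2)+1$ that has a strict global minimizer at which \eqref{growth} fails for every $N<2D^r$.
\end{itemize}
\end{theorem}

\begin{proof}
$(i)$ The epigraph of $f$ is described by $m$ quadratic polynomials and some affine ones. Theorem~\ref{thm.main} applies with
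\[
N=\max_{k\le\min\{m,n\}}\binom{n-1}{k-1}2^k\le2^mn^{m-1}.
\]

$(ii)$ Given a variable $z_1$, introduce $D+2$ new variables $z_2,\dots,z_D,a,b,c$. With $z_0:=1$, impose the four quadratic equations
\[
a=\sum_{j=1}^Dz_j^2,\qquad b=\sum_{j=1}^Dz_{j-1}z_j,\qquad c=\sum_{j=1}^Dz_{j-1}^2,\qquad b^2=ac.
\]
By the equality case of the Cauchy--Schwarz inequality, $(z_1,\dots,z_D)$ is a multiple of $(z_0,\dots,z_{D-1})$. The system therefore determines all the new variables, and $z_j=z_1^j$.

Start from a variable $t$ and repeat this construction $r$ times, using the variable $z_D$ of each block as the variable $z_1$ of the next. The feasible set is a curve parametrized by $t$. Take as objective the square of the last variable $z_D$, which equals $t^{2D^r}$ on this curve. The point with $t=0$ is the only minimizer, and the feasible point with parameter $t$ is at distance at least $|t|$ from it.
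\end{proof}

\end{document}
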